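\documentclass{amsart}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mE}{\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{remark}
\newtheorem*{thm}{{\bf Theorem}}
\newtheorem*{dfn}{{\bf Definition}}
\newtheorem*{lemA}{{\bf Lemma $\alpha$}}
\newtheorem*{lemB}{{\bf Lemma $\beta$}}
\newtheorem*{rem}{{\bf Remark}}

\numberwithin{equation}{section}

\begin{document}

\title[Density of simple zeros beyond Montgomery's range]{Improvement of the density of simple zeros of the function $\zeta\left(\frac12+it\right)$ by frequencies beyond Montgomery's range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, without any hypothesis, that more than $67.6\%$ of the zeros of $\zeta(s)$ are simple and lie on the critical line. The largest proved value known to us was $67.35\%$. The gain comes from frequencies beyond the range of Montgomery's pair correlation theorem, where no mean square is available. We cut off the singular values of the corresponding block of Weil's form, and estimate them by the trace norm and a mollifier of length $T^{0.57}$.
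\end{abstract}

\maketitle

\section{Introduction}

Let $N(T)$ count the zeros $\rho$ of $\zeta(s)$ with $0<\im\rho\le T$, with multiplicity. Let $N_0(T)$ count those on the critical line, and $N_0^s(T)$ those which are simple and on the line. Hardy and Littlewood \cite{HL} found that $N_0(T)\gg T$, and Selberg \cite{Se} that
\be\label{1.1}
N_0(T)\gg N(T).
\ee
Two directions of research begin here. The first shortens the interval: Moser \cite{Mo} carried the Hardy--Littlewood bound to intervals of length $T^{5/12+\epsilon}$, and Karatsuba \cite{Ka} carried (\ref{1.1}) to length $T^{27/82+\epsilon}$. The second, which we follow, asks for the size of
\[
\kappa=\liminf_{T\to\infty}\frac{N_0^s(T)}{N(T)} .
\]
Levinson's mollifier method \cite{Le} led Conrey \cite{Co} to $\kappa>2/5$. In 2026 an argument found by Claude and verified by Alp\"oge and Furman \cite{AF}, with a second proof by Lamzouri \cite{La}, gave
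\be\label{1.2}
\kappa\ge 0.67250\dots
\ee
A series of computer-assisted refinements ended with Knausg\aa rd's estimate \cite{Kn}
\be\label{1.3}
\kappa\ge 0.67353\dots,
\ee
and it is shown there that this scheme cannot pass $0.67383$. (The survey in \cite{Kn} also records a much larger claimed value, whose analytic part its authors leave unverified.)

The only arithmetic input of (\ref{1.2}) and (\ref{1.3}) is Montgomery's theorem \cite{Mon} in its unconditional form \cite{BGST}, that is, a mean square over the primes up to $T$. Below we bring in the primes up to $T^{1.04}$ and obtain
\be\label{1.4}
\kappa>0.676 .
\ee
The mean square over these primes is not known, even in order of magnitude. We avoid it by two observations. First, the new primes occupy one block of Weil's Hermitian form, and the singular values of this block may be cut off near $1$. Second, a sum of cut-off singular values is controlled by the trace norm, and the trace norm of a bilinear sum needs only the mean squares of its two \emph{factors}.

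The operator of Section 2 and the inequality (\ref{3.6}) come from \cite{AF}, \cite{La}. Our decomposition of $\Lambda(n)$ is a smoothed form of Vaughan's identity \cite{Va}, with Selberg's weights (comp.\ \cite{Gr}). Its linear part is treated by Conrey's mean value theorem \cite{Co}. Divisor sums of this kind were used beyond Montgomery's range in \cite{GGOS}, for lower bounds under the generalized Riemann hypothesis.

\begin{rem}
The scope of (\ref{1.4}) is as follows.
\begin{itemize}
\item[(a)] Its gain over (\ref{1.2}) is more than three times that of (\ref{1.3}), and no computer search is involved. As far as we know, it is the first bound for $\kappa$ in which mollifiers and the method of \cite{AF} work together.
\item[(b)] In absolute terms the gain is small. Arguments using Montgomery's range alone are limited to about $0.682$ (see \cite{AF}, \cite{Kn}). Our input is of a different kind, but we do not reach that value, nor the value $19/27$ known on the Riemann hypothesis \cite{BHB}. We prove nothing about short intervals.
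\end{itemize}
\end{rem}

\section{Theorem}

\begin{thm}
We have
\be\label{2.1}
\liminf_{T\to\infty}\frac{N_0^s(2T)-N_0^s(T)}{N(2T)-N(T)}\ge 0.67607 .
\ee
\end{thm}

Summation over dyadic intervals gives (\ref{1.4}). For the proof we put
\be\label{2.2}
\begin{gathered}
L=\ln T,\quad \mN=\frac{TL}{2\pi},\quad \delta=0.04,\quad \theta=0.57,\quad \eta=0.476,\\
I_0=(0,\delta),\quad I_1=(1,1+\delta),\quad \hat f(\xi)=\frac1{2\pi}\int f(t)e^{it\xi}\,dt .
\end{gathered}
\ee
The symbols $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ stand for the operator, Hilbert--Schmidt and trace norms. The constant $D$ is arbitrarily large.

Fix a Schwartz function $\chi\ge0$ with $\int\chi=1$ and $\supp\hat\chi\subset[-\frac18,\frac18]$. For a fixed $W\in C_c^\infty(1,2)$ with $0\le W\le1$, let
\[
u(t)=\int W(\tau/T)\chi(t-\tau)\,d\tau,\qquad g=u^2 .
\]
These functions are entire, and their values on the real axis lie in $[0,1]$. If $(f,\Phi)$ is $(u,W)$ or $(g,W^2)$, then
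\be\label{2.3}
\begin{gathered}
f(t)=\Phi(\re t/T)+\mO(1/T)\quad(|\im t|\le1),\\
\supp\hat f\subset[-\tfrac14,\tfrac14],\qquad \hat f(\xi)\ll T(1+T|\xi|)^{-D}.
\end{gathered}
\ee
In the same strip $f(t)\ll(T+|t|)^{-D}$ when $\re t/T$ is outside a fixed neighbourhood of $\supp W$.

Write the zeros as $\rho=\frac12+i\gamma$, with $\gamma$ complex, and put
\be\label{2.4}
F(x)=\sum_{T<\re\gamma\le2T}g(\gamma)e^{i\gamma Lx},
\ee
counting multiplicities. Let $G$ be the operator on $L^2(0,1+\delta)$ with kernel $F(x-y)$. It is self-adjoint and of finite rank. Let $A=\sqrt\omega\,G\sqrt\omega$, where
\be\label{2.5}
\omega(x)=\begin{cases}\eta,&x\in I_0\cup I_1,\\ 1.08264-1.05\,(x-0.52)^2,&\delta\le x\le1 .\end{cases}
\ee
Then $\omega>0$ and $\int\omega=1$. Differences $|x-y|>1$ occur only in the block
\[
C:L^2(I_0)\to L^2(I_1)
\]
of $G$ and in its adjoint.

\begin{dfn}
Let $C=\sum_jc_j\,e_j'e_j^*$ be a singular value decomposition, with $c_j>0$ and orthonormal systems $e_j\in L^2(I_0)$, $e'_j\in L^2(I_1)$. The numbers
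\be\label{2.6}
\bar c_j=\min\{c_j,\max(1,d_j)\},\qquad d_j=\tfrac12\big(\langle Ge_j,e_j\rangle+\langle Ge'_j,e'_j\rangle\big),
\ee
are called \emph{the cut-off singular values} of $C$.
\end{dfn}

\section{Main lemmas and proof of Theorem}

\subsection{}
The first lemma covers Montgomery's range, and the second covers the new block.

\begin{lemA}
We have $\tr A=(\int W^2+o(1))\mN$ and
\be\label{3.1}
\|A\|_2^2-2\eta^2\|C\|_2^2\le\big(1.310671-2\eta^2\delta^2+o(1)\big)\mN .
\ee
\end{lemA}

\begin{lemB}
We have
\be\label{3.2}
\sum_j\bar c_j^{\,2}\le(0.771+o(1))\,\delta\mN .
\ee
\end{lemB}

\subsection{}
We deduce the Theorem. Let $s=N_0^s(2T)-N_0^s(T)$. Let $m$ be the number of distinct multiple zeros on the line plus the number of distinct pairs $\{\gamma,\bar\gamma\}$ off the line, both with $T<\re\gamma\le2T$. Thus
\be\label{3.3}
s+2m\le N(2T)-N(T)=(1+o(1))\mN .
\ee
With $v_\gamma(x)=\sqrt{\omega(x)}\,e^{i\gamma Lx}$ we have $A=\sum g(\gamma)v_\gamma v_{\bar\gamma}^*$, and $v_\gamma$ is a unit vector for real $\gamma$. Write $A=P+Q$, where $P$ comes from the simple zeros on the line. Then $P\ge0$, and its rank and trace are at most $s$. A multiple zero on the line contributes an operator of rank at most one. A pair contributes an operator $ab^*+ba^*$, which has at most one positive eigenvalue. Hence $Q$ has at most $m$ positive eigenvalues.

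Let $\mathcal J=\{j:c_j>\bar c_j\}$ and $e_j^\pm=(e_j\pm e'_j)/\sqrt2$. Replacing each $c_j$ by $\bar c_j$ turns $A$ into
\[
A_1=A-\eta\sum_{j\in\mathcal J}(c_j-\bar c_j)\big(e_j^+(e_j^+)^*-e_j^-(e_j^-)^*\big).
\]
Put $\Pi=1-\sum_{j\in\mathcal J}e_j^-(e_j^-)^*$ and $A_2=\Pi A_1\Pi$. Then $A_2\le\Pi A\Pi$. For $j\in\mathcal J$ we have $\langle A_1e_j^-,e_j^-\rangle=\eta(d_j-\bar c_j)\le0$. Therefore
\be\label{3.4}
\tr A_2\ge\tr A_1=\tr A,
\ee
\be\label{3.5}
\|A_2\|_2^2\le\|A_1\|_2^2=\|A\|_2^2-2\eta^2\|C\|_2^2+2\eta^2\sum_j\bar c_j^{\,2}.
\ee

Write $A_2=P_2+Q_2$ with $P_2=\Pi P\Pi$. Since $Q_2\le\Pi Q\Pi$, the operator $Q_2$ has at most $m$ positive eigenvalues. So the rank--trace inequality of \cite{AF} applies:
\be\label{3.6}
4\tr A_2-\|A_2\|_2^2\le3s+4m .
\ee
We include its short proof (comp.\ \cite{La}). Let $\Pi_1$ project onto the positive spectral subspace of $Q_2$, let $\Pi_2$ project onto the range of $(1-\Pi_1)P_2(1-\Pi_1)$, and let $\Pi_3=1-\Pi_1-\Pi_2$. Then
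\[
\tr A_2(1-\Pi_1)\le s,\qquad \tr A_2\Pi_3\le0 .
\]
Hence $R=2\Pi_1+\Pi_2=2-(1-\Pi_1)-\Pi_3$ satisfies $\tr A_2R\ge2\tr A_2-s$. Also $\tr R^2\le4m+s$. Now (\ref{3.6}) follows from $\|A_2-R\|_2^2\ge0$.

By the two lemmas and (\ref{3.5}),
\[
\|A_2\|_2^2\le\big(1.310671+2\eta^2\delta(0.771-\delta)+o(1)\big)\mN\le(1.32393+o(1))\mN .
\]
Together with (\ref{3.3}), (\ref{3.4}) and (\ref{3.6}) this gives
\[
s\ge\Big(4\int W^2-2-1.32393-o(1)\Big)\mN .
\]
We may take $\int W^2$ as near to $1$ as we wish, and (\ref{2.1}) follows.

The remaining sections prove the lemmas.

\section{Mean values of the kernels}

\subsection{}
For an arithmetic function $\nu$ let
\be\label{4.1}
K^f_\nu(x)=L\sum_n\frac{\nu(n)}{\sqrt n}\,\hat f(Lx-\ln n),\qquad K_\nu=K_\nu^g .
\ee
The sum is locally finite by (\ref{2.3}). Since $\widehat{ff'}=\hat f*\hat f'$, we have
\be\label{4.2}
\int K^f_\nu(z-y)K^{f'}_{\nu'}(y-x)\,dy=K^{ff'}_{\nu*\nu'}(z-x),
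\ee
where $\nu*\nu'$ is the Dirichlet convolution. We denote its unit by $\iota$, and put
\[
\ell(n)=\frac{\ln n}L,\qquad \psi(n)=\frac{\Lambda(n)}L,\qquad \lambda_p(n)=\sum_{m\mid n}\mu(m)\,p(\ell(m)).
\]
Here $p$ is a \emph{profile}: a real Lipschitz function on $[0,\infty)$ which vanishes for $x\ge\theta$ and whose derivative has bounded variation. For a number $a\le\theta$, the symbol $\lambda_a$ refers to the profile $(a-x)_+$. Every profile is a superposition of these:
\be\label{4.3}
p(x)=\int(a-x)_+\,dp'(a).
\ee

We say that $(\nu,\nu')$ \emph{has density} $\varrho$ on an interval if, for each compact subinterval $\Delta$,
\[
\frac1\mN\re\int_\Delta K^f_\nu\,\overline{K^f_{\nu'}}\,dx\longrightarrow\int\Phi^2\cdot\int_\Delta\varrho(x)\,dx .
\]
The weight is $f=g$ unless we say otherwise. In upper bounds we drop the factor $\int\Phi^2\le1$.

\subsection{}
We claim that, for fixed profiles $p,q$,
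\be\label{4.4}
(\lambda_p,\lambda_q)\ \text{ has density }\ \int_{\max(x-1,0)}^xp'(y)q'(y)\,dy\ \text{ on }(0,2),
\ee
and that
\be\label{4.5}
\int_0^2|K_{\lambda_p}|^2\,dx\ll\mN\quad\text{uniformly for }\int|dp'|\ll1 .
\ee

The input is Conrey's theorem \cite{Co}, in the form for two polynomials given in \cite[Theorem 1.2]{PR}. Let $1\le N_1,N_2\le T^\theta$ and
\[
a_m=\mu(m)\ln^+(N_1/m),\qquad b_n=\mu(n)\ln^+(N_2/n).
\]
Let $\alpha$ be real with $0<|\alpha|\ll1/L$. Then
\be\label{4.6}
\begin{split}
&\int\big|\zeta(\tfrac12+\alpha+it)\big|^2\sum_{m,n}\frac{a_mb_n}{\sqrt{mn}}\Big(\frac nm\Big)^{it}W^4\Big(\frac tT\Big)dt\\
&=\int\Big\{\zeta(1+2\alpha)\Sigma(\alpha)+\zeta(1-2\alpha)\Big(\frac{2\pi}t\Big)^{2\alpha}\Sigma(-\alpha)\Big\}W^4\Big(\frac tT\Big)dt+\mO(T^{0.999}),
\end{split}
\ee
where
\[
\Sigma(\alpha)=\sum_{m,n}a_mb_n\frac{(m,n)^{1+2\alpha}}{(mn)^{1+\alpha}} .
\]
The error term of \cite{PR} is explicit in $N_1,N_2$, and in this range it is $\ll T^{1/2+7\theta/8+\epsilon}$. By (\ref{4.3}) and bilinearity, (\ref{4.6}) remains true for $a_m=b_m=\mu(m)h(\ell(m))$ with any profile $h$, uniformly for $\int|dh'|\ll1$.

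We evaluate $\Sigma(\alpha)$ for these coefficients. Let $\alpha=\tau/L$ with $\tau$ fixed, and $h_1(x)=e^{-\tau x}h(x)$. Selberg's diagonalization gives
\[
\Sigma(\alpha)=\sum_{r\le T^\theta}\frac{\mu^2(r)}{r^{1-2\alpha}}\prod_{\varpi\mid r}\big(1-\varpi^{-1-2\alpha}\big)\Bigg(\sum_{(m,r)=1}\frac{\mu(m)}mh_1(\ell(rm))\Bigg)^2,
\]
where $\varpi$ runs over primes. The product is $(1+o(1))\varphi(r)/r$. For $M\ge1$ we have (see \cite{Gr})
\[
\sum_{m\le M,\ (m,r)=1}\frac{\mu(m)}m\ln\frac Mm=\frac r{\varphi(r)}+\mO\Big(\frac{\sigma_{-1/2}(r)}{\ln^22M}\Big).
\]
By (\ref{4.3}), the inner sum in $\Sigma(\alpha)$ is therefore
\[
-\frac{r\,h_1'(\ell(r))}{L\,\varphi(r)}+\mO\Big(\frac{\sigma_{-1/2}(r)}L\int\frac{|dh_1'(a)|}{(1+L|a-\ell(r)|)^2}\Big).
\]
Fixed powers of $\sigma_{-1/2}(r)$ are bounded on average, so the error contributes $\mO(L^{-2})$. As $\sum_{r\le M}\mu^2(r)/\varphi(r)=\ln M+\mO(1)$, we arrive at
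\be\label{4.7}
L\,\Sigma(\tau/L)\longrightarrow\int_0^\theta(h'-\tau h)^2\,dx .
\ee
The left side is uniformly bounded for $\int|dh'|\ll1$.

Now put $\mathcal D(s)=\zeta(s)\sum_m\mu(m)p(\ell(m))m^{-s}$ and consider
\[
K^\flat(x)=\frac L{2\pi}e^{\tau x}\int g(t-i\tau/L)\,\mathcal D(\tfrac12+\tau/L+it)\,e^{itLx}\,dt .
\]
For $\tau=L$ this integral equals $K_{\lambda_p}(x)$. For $|\tau|<L/2$ it is independent of $\tau$, and we let $K^\flat$ denote this value. The residue at the pole contains the factor $g(-i/2)$, so $K^\flat=K_{\lambda_p}+\mO(T^{-D})$ for $|x|\le2$.

Fix $\tau\ne0$. We apply Plancherel's theorem, then (\ref{4.6}) and (\ref{4.7}) with $h(x)=e^{-\tau x}p(x)$. The error in (\ref{2.3}) is harmless, because $\int_T^{2T}|\mathcal D|^2\,dt\ll T^{1+\theta+\epsilon}$ on this line. We find that $(\mN\int W^4)^{-1}\int e^{-2\tau x}|K^\flat|^2dx$ tends to
\[
\frac1{2\tau}\int_0^\theta\big\{(h'-\tau h)^2-e^{-2\tau}(h'+\tau h)^2\big\}dx
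=p(0)^2+\frac{1-e^{-2\tau}}{2\tau}\int_0^\theta p'(y)^2e^{-2\tau y}\,dy .
\]
The right side is the Laplace transform of a point mass at $0$ plus the density (\ref{4.4}) with $q=p$. The continuity theorem for Laplace transforms and polarization give (\ref{4.4}). The case $\tau=1$ gives (\ref{4.5}).

\subsection{}
Next, for $0\le a\le\theta$,
\be\label{4.8}
(\psi,\psi)\text{ has density }x,\qquad(\psi,\lambda_a)\text{ has density }\min(a,x)\qquad\text{on }[0,1].
\ee
The first statement also holds with the weight $f=u$. If $\psi$ is restricted to $n\le T^\theta$ or to $n>T^\theta$, the densities are restricted to $x\le\theta$ or to $x>\theta$.

Indeed, on $[0,1-\epsilon]$ the products of two different terms of (\ref{4.1}) are negligible by (\ref{2.3}). The diagonal gives
\[
\mN\int\Phi^2\cdot\sum_{\ell(n)\in\Delta}\frac{\psi(n)\nu'(n)}n+o(\mN).
\]
We have $\lambda_a(\varpi^j)=\min(a,\ell(\varpi))$, so Mertens' formula gives (\ref{4.8}) on $[0,1-\epsilon]$. Only $T^{1-\epsilon}/2\le n\le2T$ contribute to $[1-\epsilon,1]$. Plancherel's theorem and the mean value theorem for Dirichlet polynomials show that the integral of $|K^f_\psi|^2$ over this interval is $\mO(\epsilon\mN)$. By (\ref{4.5}) and Cauchy's inequality we may let $\epsilon\to0$.

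\section{Proof of Lemma $\alpha$ and the short blocks}

\subsection{}
We apply the explicit formula (see \cite[\S5.5]{IK}) to $g(t)e^{itLx}$. For $|x|\le2$ the pole terms and the zeros omitted from (\ref{2.4}) contribute $\mO(T^{-D})$. The gamma factor gives the weight $\frac1{2\pi}(L+\mO(1))$ on $[T,2T]$. Hence
\be\label{5.1}
F(x)=K_\iota(x)-K_\psi(x)-\overline{K_\psi(-x)}+\mE(x),
\ee
where $\mE(0)\ll T$ and, by Plancherel's theorem, $\int_{-2}^2|\mE|^2\,dx\ll T/L=o(\mN)$.

The first three terms of (\ref{5.1}) have disjoint supports, as $\ln2>\frac12$. Consequently $\tr A=F(0)=(\int W^2+o(1))\mN$. The measure $\mN^{-1}|K_\iota|^2dx$ tends to a mass $\int W^4$ at $0$. The left side of (\ref{3.1}) involves only $|x-y|\le1$, and the mean of $|x-y|$ over $I_1\times I_0$ is $1$. By (\ref{4.8}), this left side is at most
\[
\Big(\int\omega^2+\iint|x-y|\,\omega(x)\omega(y)\,dx\,dy-2\eta^2\delta^2+o(1)\Big)\mN .
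\]
For (\ref{2.5}) the two integrals are $0.9869640\dots$ and $0.3237065\dots$ Their sum is less than $1.310671$, which proves Lemma $\alpha$.

\subsection{}
Let $B$ be the operator on $L^2(I)$, where $I=I_0$ or $I_1$, with kernel
\[
K_\psi(x-y)+\overline{K_\psi(y-x)} .
\]
Let $B_\pm$ be its positive and negative parts. For every choice of $W$,
\be\label{5.2}
\|B\|_2^2\le\Big(\frac{\delta^3}3+o(1)\Big)\mN,\qquad\tr B_+=\tr B_-\le\Big(\frac{\delta^2}{2\sqrt3}+o(1)\Big)\mN .
\ee
The first bound follows from (\ref{4.8}). For the second, (\ref{4.2}) writes the kernel as
\[
\int K^u_\iota(x-z)\big\{K^u_\psi(z-y)+\overline{K^u_\psi(y-z)}\big\}\,dz,
\]
with $z$ at distance at most $1/L$ from $I$. The two factors have squared Hilbert--Schmidt norms at most $(\delta+o(1))\mN$ and $(\delta^3/3+o(1))\mN$. So $\|B\|_1\le(\delta^2/\sqrt3+o(1))\mN$. Finally $\tr B=0$, since the kernel vanishes on the diagonal.

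\section{Decomposition of the block $C$}

\subsection{}
Let $\psi_1$ and $\psi_2$ be the restrictions of $\psi$ to $n\le T^\theta$ and $n>T^\theta$. From $\Lambda*1=\ln$ we get
\[
\psi*\lambda_\theta=\ell\lambda_\theta-\lambda_{p_\theta},\qquad\text{where }p_a(x)=x(a-x)_+ .
\]
The function $\lambda_\theta-\theta\iota$ agrees with $\psi_1$ for $n\le T^\theta$. Thus $\psi_2*(\lambda_\theta-\theta\iota)$ agrees with $\psi_1*\psi_2$ for $n\le T^{2\theta}$, and so
\be\label{6.1}
\theta\psi=\ell\lambda_\theta-\lambda_{p_\theta}-\psi_1*(\lambda_\theta-\theta\iota+\psi_2)\qquad(n\le T^{2\theta}).
\ee
Note that $2\theta>1+\delta$. From $\Lambda*\mu=-\mu\ln$ we get a second identity, for $a\le\theta$:
\be\label{6.2}
\sum_{r\mid n}\psi_1(r)\,\lambda_{a-\ell(r)}(n/r)=-\lambda_{p_a}(n).
\ee
We shall use it to reduce the mean square of the long factor in (\ref{6.1}).

Choose a second function $\tilde W$ as in Section 2, equal to $1$ near $\supp W$, and let $\tilde g$ be the corresponding weight. Then $\int|\tilde gg-g|\ll T^{-D}$, so $K^{\tilde gg}$ may be replaced by $K$ for $|x|\le2$. For $z\in I_1$ and $x\in I_0$ put
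\[
k=z-x,\qquad a=z-0.47\le\theta,\qquad X(z,y)=K^{\tilde g}_{\psi_1}(z-y).
\]
The kernel $X$ vanishes unless $0.43-1/L<y<1+\delta$. We have, uniformly,
\be\label{6.3}
K_{\ell\lambda_\theta}(k)=kK_{\lambda_\theta}(k)+o(1),
\ee
\be\label{6.4}
\int X(z,y)K_{\lambda_{y-0.47}}(y-x)\,dy=-K_{\lambda_{p_a}}(k)+o(1).
\ee
For (\ref{6.3}) we replace $\ell(n)$ by $k$. For (\ref{6.4}) we replace $y-0.47$ by $a-\ell(r)$ in the $r$-th term of $X$, and then use (\ref{4.2}) and (\ref{6.2}). Here $|\lambda_b(m)-\lambda_{b'}(m)|\le|b-b'|\,d(m)$. By (\ref{2.3}), the error in both cases is
\[
\ll\sum_{|Lk-\ln n|\le1}\frac{n^{\epsilon-1/2}}{(1+T|Lk-\ln n|)^2}\ll T^{-1/3}.
\]

We pass from (\ref{6.1}) to kernels by (\ref{4.2}) and (\ref{6.3}), and use twice the relation (\ref{6.4}). The term $\theta\iota$ drops out because $y-x>0.38$. The result is
\be\label{6.5}
\theta K_\psi(k)=U(z,x)-\int X(z,y)\,K_{\lambda_\theta+\psi_2-2\lambda_{y-0.47}}(y-x)\,dy+o(1),
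\ee
where
\be\label{6.6}
U(z,x)=kK_{\lambda_\theta}(k)+K_{\lambda_{2p_a-p_\theta}}(k).
\ee

For $y\in I_1$ the term $\psi_2$ in (\ref{6.5}) reproduces the unknown block, so we move it to the left side. Let $\Psi$ be the operator on $L^2(I_1)$ with kernel $K^{\tilde g}_\psi(z-y)$, and let
\be\label{6.7}
Y(y,x)=\begin{cases}K_{\lambda_\theta+\psi_2-2\lambda_{y-0.47}}(y-x),&0.42<y<1,\\ K_{\lambda_\theta-2\lambda_{y-0.47}}(y-x),&y\in I_1 .\end{cases}
\ee
By (\ref{5.1}), the kernel of $C$ is $-K_\psi(k)+\mE(k)$. Therefore
\be\label{6.8}
(\theta+\Psi)C=-U+XY+R_1+R_2,\qquad\|R_1\|_2=o(\sqrt\mN),\quad\|R_2\|_1=o(\mN),
\ee
where $R_2=\Psi\mE$.

\subsection{}
Put $v_j=c_j$ if $c_j\le1$, and $v_j=\bar c_j/c_j$ if $c_j>1$. Let
\[
t_j=c_jv_j,\qquad S=\sum_jt_j,\qquad V=\sum_jv_j\,e_j'e_j^*,\qquad H=CV^*=\sum_jt_j\,e_j'(e'_j)^* .
\]
Then $\|V\|\le1$ and $\|V\|_2^2\le S$. We multiply (\ref{6.8}) by $V^*$ and take the real part of the trace. This gives
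\be\label{6.9}
\theta S\le w_1+w_2+w_3+o\big(\mN+\sqrt{\mN S}\big),
\ee
\[
w_1=\|U\|_2\sqrt S,\qquad w_2=\|XY\|_1,\qquad w_3=\tfrac12\big|\tr(\Psi+\Psi^*)H\big| .
\]

\section{Estimates of $w_1,w_2$}

\subsection{}
Fix $z$. By (\ref{4.4}) and (\ref{6.6}), the limiting density of $|U(z,x)|^2$ at the point $k$ is at most $\int_0^\theta p'(y)^2dy$, where
\[
p(y)=(k-y)(\theta-y)_++2y(a-y)_+ .
\]
This integral equals
\[
\int_0^\theta(k+\theta-2y)^2dy-\frac43a^3+\frac43a^3=\theta k^2+\frac{\theta^3}3 .
\]
By (\ref{4.5}) we may integrate over $z$ by dominated convergence. The mean of $k^2$ over $I_1\times I_0$ is $1+\delta^2/6$. Hence $\|U\|_2^2\le(0.632+o(1))\delta^2\mN$, and
\be\label{7.1}
w_1\le(0.159+o(1))\sqrt{\delta\mN S}.
\ee

\subsection{}
Fix $y$, and put $b=(y-0.47)_+$ and $v=y-x$, so that $b\le\min(v,\theta)$. By (\ref{4.4}), the pair $(\lambda_a,\lambda_{a'})$ has density $\min(a,a',v)$ at $v\le1$. With (\ref{4.8}), this shows that for $y<1$ the density of $|Y(y,x)|^2$ is
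\[
v-4b+4b=v\quad(v<\theta),\qquad\theta+v+4b+2\theta-4b-4b=3\theta+v-4b\quad(v>\theta).
\]
For $y\in I_1$ the derivative of the profile in (\ref{6.7}) is $\pm1$ on $(0,\theta)$, so the density is at most $\theta$. The density of $|X(z,y)|^2$ is $z-y$ for $0<z-y<\theta$, and $0$ otherwise.

Averaging over $z\in I_1$ and over $x\in I_0$, we obtain the functions
\[
\varrho_X(y)=\begin{cases}\big(\theta^2-(1-y)^2\big)/(2\delta),&0.43<y<0.47,\\1.02-y,&0.47<y<1,\\(1.04-y)^2/(2\delta),&1<y<1.04,\end{cases}
\]
\[
\varrho_Y(y)=\begin{cases}y-0.02,&0.43<y<0.57,\\y-0.02+(y-0.57)(3.59-4y)/\delta,&0.57<y<0.61,\\3.57-3y,&0.61<y<1,\\0.57,&1<y<1.04 .\end{cases}
\]
Let $X_\Delta$, $Y_\Delta$ be the parts of $X$, $Y$ with $y$ in an interval $\Delta$. By (\ref{4.5}) and dominated convergence,
\[
\|X_\Delta Y_\Delta\|_1\le\|X_\Delta\|_2\|Y_\Delta\|_2\le\Big\{\Big(\int_\Delta\varrho_X\int_\Delta\varrho_Y\Big)^{1/2}+o(1)\Big\}\delta\mN .
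\]
The part with $y<0.43$ contributes $o(\mN)$, since there $\|X_\Delta\|_2^2=o(\mN)$. We divide the rest into seven intervals; all entries in the table are exact or rounded upwards.
\[
\begin{array}{c|l|l|c}
\Delta&\int_\Delta\varrho_X&\int_\Delta\varrho_Y&\text{root of the product}\\\hline
(0.43,\,0.45)&0.002817&0.0084&0.0049\\
(0.45,\,0.57)&0.058317&0.0588&0.0586\\
(0.57,\,0.61)&0.0172&0.046867&0.0284\\
(0.61,\,0.81)&0.062&0.288&0.1337\\
(0.81,\,0.93)&0.018&0.1152&0.0456\\
(0.93,\,1)&0.00385&0.04725&0.0135\\
(1,\,1.04)&0.000267&0.0228&0.0025
\end{array}
\]
Adding the last column, we get
\be\label{7.2}
w_2\le(0.2872+o(1))\,\delta\mN .
\ee

\section{Estimate of $w_3$ and proof of Lemma $\beta$}

The operator with kernel $K_\iota(x-y)$ is a compression of multiplication by $g$ on the Fourier side, so it lies between $0$ and $1$. By (\ref{5.1}) we therefore have $d_j\le1+\beta_j$, where
\[
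\beta_j=\tfrac12\big(\langle(\mE-B)e_j,e_j\rangle+\langle(\mE-B)e'_j,e'_j\rangle\big).
\]
By (\ref{5.2}),
\be\label{8.1}
\sum_j\beta_j^2\le\Big(\frac{\delta^3}3+o(1)\Big)\mN .
\ee
From the definitions,
\be\label{8.2}
t_j=\bar c_j^{\,2}\le1\quad(c_j\le1),\qquad1\le t_j=\bar c_j\le1+(\beta_j)_+\quad(c_j>1).
\ee
Hence $H=H_1+H_2$ with $0\le H_1\le1$ and $\|H_2\|_2^2\le\sum\beta_j^2$. The operator $\Psi+\Psi^*$ is the operator $B$ formed with $\tilde W$. So (\ref{5.2}) and (\ref{8.1}) give
\be\label{8.3}
w_3\le\Big(\frac\sigma2+o(1)\Big)\delta\mN,\qquad\sigma=\frac\delta{2\sqrt3}+\frac{\delta^2}3<0.0121 .
\ee

Write $S=t\,\delta\mN$. By (\ref{6.9}), (\ref{7.1}), (\ref{7.2}) and (\ref{8.3}),
\[
0.57\,t\le(0.159+o(1))\sqrt t+0.2933+o(1),
\]
and consequently
\be\label{8.4}
t\le0.758+o(1).
\ee

It remains to pass from $t_j$ to $\bar c_j^{\,2}$. By (\ref{8.2}),
\[
\sum_j\bar c_j^{\,2}\le S+\sum_{c_j>1,\ \beta_j>0}\beta_j+\sum_j\beta_j^2 .
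\]
The middle sum has at most $S\ll\mN$ terms. By Cauchy's inequality $\mE$ contributes $o(\mN)$ to it, and by (\ref{5.2}) the operators $B$ contribute at most $(\delta^2/(2\sqrt3)+o(1))\mN$. With (\ref{8.1}) and (\ref{8.4}) we conclude that
\[
\sum_j\bar c_j^{\,2}\le(0.758+\sigma+o(1))\,\delta\mN\le(0.771+o(1))\,\delta\mN .
\]
This is (\ref{3.2}), and the proof of the Theorem is complete.

\end{document}
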